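# Darboux transformation of conservative solutions and stability of multi-solitons for the Camassa-Holm equation and two-component Camassa-Holm system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an $N$-fold Darboux transformation (DT) for conservative weak solutions of the Camassa-Holm (CH) equation and the two-component Camassa-Holm (2CH) system. The seed may have sign-changing momentum and may break. For finite-energy solutions on a nonzero background, the DT is a bijection which inserts any $N$ eigenvalues outside the continuous spectrum and raises the energy by an explicit amount. We deduce that the energy distance from any such solution to a family of smooth $N$-solitons stays comparable to its initial value for all time. We also prove that all soliton-cuspon solutions are orbitally stable, with a Hölder rate.

## 1 Introduction

The Camassa-Holm (CH) equation [1] is the case $\rho=0$ of the two-component Camassa-Holm (2CH) system [2, 3]
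$$m_t+2mu_x+m_xu+\rho\rho_x=0,\qquad \rho_t+(u\rho)_x=0,\qquad m=u-u_{xx}.\tag{1}$$
Both are integrable models of shallow water waves. The CH equation with momentum $u-u_{xx}+k^2$ is carried to (1), on the background $k^2$, by $u\mapsto k^2+u(x-k^2t,t)$.

Parametric multi-solitons of the CH equation were found by Li and Zhang [4] and Matsuno [5], among others. Xia, Zhou and Qiao [6] obtained Wronskian formulas by passing to a negative order KdV equation and applying the Darboux transformation (DT) to a constant seed. Rasin and Schiff [7] then gave a Bäcklund transformation in the original variables, and Ivanov, Lyons and Orr [8] constructed soliton-cuspon solutions by dressing. Multi-solitons and Bäcklund transformations of the 2CH system appear in [9, 10, 11].

These constructions start from smooth seeds, and the reciprocal transformation in [6] needs a positive momentum. General solutions break in finite time. They continue as conservative weak solutions [12, 13, 14], for which $m$ is only a distribution and the energy is a measure.

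The stability theory has similar restrictions. Constantin and Strauss [15] treated one smooth soliton, and ordered, widely separated trains were treated in [16, 17]. Wang and Liu [18] studied smooth CH multi-solitons through the bi-Hamiltonian structure. Chen, Lan, Liu and Wang [19] proved their orbital and asymptotic stability in $H^1$ for data whose momentum, minus the background, is a nonnegative finite measure. Palacios [20] recently proved orbital stability, without a rate, for a single cuspon under the conservative flow.

In this paper we prove three results, none of which needs a sign condition.

* A closed-form $N$-fold DT acts on conservative solutions of (1), through wave breaking (Theorem 1).
* For finite energy on a nonzero background, it is a bijection which inserts $N$ eigenvalues and adds an explicit energy (Theorem 2). The CH solitons of [6] are the case of a constant seed and positive eigenvalues.
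* The energy distance $\delta(t)$ to a family of smooth $N$-solitons obeys $C^{-1}\delta(0)\le\delta(t)\le C\delta(0)$ for all $t$. For families containing cuspons, $\delta(t)\le C(\delta(0)^\alpha+\delta(0))$ with some $\alpha>0$ (Theorem 3).

Several ingredients are borrowed. The link between (1) and the negative AKNS flow is due to Chen, Liu and Zhang [2], and our Lagrangian Lax pair is a gauge transform of that of Eckhardt and Grunert [21]. The matrix algebra in Step 1 of Section 3 is Sakhnovich's form [22] of double commutation [23]. Lowering an energy by deleting eigenvalues is familiar for Schrödinger operators [24]. Koch and Tataru [25] used soliton removal to prove stability for the cubic Schrödinger equation; see [26] for a variational approach to KdV.

Section 2 sets up the Lagrangian form of (1) and describes the procedure. Section 3 carries it out, Section 4 proves stability, and Section 5 discusses what remains open.

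## 2 A Lagrangian transformation for the CH equation and 2CH system

We replace the reciprocal coordinate by a particle label $\xi$, following [12, 13, 14]. A *state* consists of locally Lipschitz functions $X,U$ and locally bounded functions $h,r$ of $\xi$ such that
$$H=\begin{pmatrix}h&U_\xi\\U_\xi&X_\xi\end{pmatrix}\ge0,\qquad \det H=r^2,$$
with $\operatorname{tr}H$ locally bounded away from zero. Its Eulerian variables are given by $u\circ X=U$ and the push-forwards
$$X_\#(r\,d\xi)=\rho\,dx,\qquad X_\#(h\,d\xi)=(u_x^2+\rho^2)\,dx+\nu_s .$$
Here the singular measure $\nu_s$ comes from the set $\{X_\xi=0\}$. All constructions below are invariant under a change of label.

A *conservative solution* is a family of states satisfying
$$X_t=U,\qquad U_t=-Q,\qquad r_t=0,\tag{2}$$
$$Q_\xi=(P-U^2)X_\xi-\tfrac12h,\qquad P_\xi=QX_\xi,\qquad h_t=2(U^2-P)U_\xi .\tag{3}$$
We require $X,U,P,Q$ to be continuous in $(\xi,t)$, with $h$ and their $\xi$-derivatives locally bounded. Time equations are understood in integrated form. This is the system from which global weak solutions of (1) are built in [12, 13, 14].

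Set
$$p=e^X,\quad W=U_\xi+UX_\xi,\quad K=h+2UU_\xi+U^2X_\xi,\quad s=p^{-1}(P+Q-\tfrac12U^2),$$
$$J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad \sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad L=\begin{pmatrix}p^{-1/2}&0\\Up^{-1/2}&p^{1/2}\end{pmatrix},$$
$$M=JL^THL=\begin{pmatrix}W&p_\xi\\-K/p&-W\end{pmatrix},\qquad V=\begin{pmatrix}0&-p/2\\s&0\end{pmatrix}.$$
Given (2), the system (3) is equivalent to the negative order AKNS system
$$V_\xi=\tfrac14[M,\sigma],\qquad M_t=[V,M].\tag{4}$$
Indeed, the $(1,2)$ entries of (4) are identities, and the remaining entries read
$$W_t=\tfrac12K-p_\xi s,\qquad s_\xi=-K/(2p),\qquad (K/p)_t=-2sW.$$
The first is the equation for $Q_\xi$. Given it, the second is the equation for $P_\xi$ and the third is the equation for $h_t$.

System (4) is the compatibility condition of
$$Y_\xi=zMY,\qquad Y_t=(\tfrac14\lambda\sigma+V)Y,\qquad \lambda=1/z.\tag{5}$$
Joint solutions exist at our regularity. One solves the first equation at one time and extends by the second; then $Y_\xi-zMY$ solves the second equation with zero data.

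With $Y=(p^{1/2}f,\,p^{-1/2}b)^T$, (5) becomes
$$f_\xi=(zW-\tfrac12X_\xi)f+zX_\xi b,\qquad b_\xi=-zKf-(zW-\tfrac12X_\xi)b,\tag{6}$$
$$f_t=(\tfrac14\lambda-\tfrac12U)f-\tfrac12b,\qquad b_t=psf-(\tfrac14\lambda-\tfrac12U)b.\tag{7}$$
In the unknowns $(zf,\ z(b+Uf)-f/2)$, (6) is the system of [21, Section 3]. It is shown there, by a local argument, that for $z\ne0$ its solutions correspond through $f=\psi\circ X$ to the $H^1_{\rm loc}$ solutions of
$$-\psi_{xx}+\tfrac14\psi=zm\psi+z^2(\rho^2+\nu_s)\psi .\tag{8}$$
The second unknown represents $\psi_x-zu_x\psi$.

Our procedure has three steps:

* transform the system (4);
* recover a new position and velocity with $H\ge0$;
* find the change in the eigenvalues and the energy.

## 3 Application to solving the CH equation and 2CH system

Every assertion in this section that does not involve $t$ holds for a single state.

### Step 1: Darboux transformation of the system (4)

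Take distinct nonzero reals $z_1,\dots,z_N$ and corresponding solutions $Y_j$ of (5). Put $Z=\operatorname{diag}(z_j)$, $\Lambda=Z^{-1}$ and $\Phi=(Y_1,\dots,Y_N)$. In matrix formulas, $f$ and $b$ denote the columns $(f_j)$ and $(b_j)$.

We call $(\Phi,D)$ *Darboux data* if $D$ is a real symmetric $N\times N$ matrix with
$$D\Lambda-\Lambda D=\Phi^TJ\Phi,\qquad D_\xi=-Z\Phi^TJM\Phi Z,\tag{9}$$
$$D_t=\tfrac14\Phi^TJ\sigma\Phi=-\tfrac14(fb^T+bf^T).\tag{10}$$
Such matrices exist. For $i\ne j$, the entry $D_{ij}=(f_ib_j-b_if_j)/(\lambda_j-\lambda_i)$ satisfies both differential equations by (5). For $D_{jj}$, both mixed derivatives equal $\frac14z_jY_j^TJ[\sigma,M]Y_j$, so $D_{jj}$ is determined up to a constant. Here and below we use $A^TJ=-JA$ for trace-free $A$.

Suppose that $D$ is invertible, and define
$$\tilde\Phi=\Phi D^{-1},\qquad \Pi_k=\tilde\Phi\Lambda^k\Phi^TJ,\qquad \Pi=\Pi_0,\qquad S=I+\Pi_{-1}.$$
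By (9), $Z\Phi^TJ\Phi Z=ZD-DZ$. Multiplying out, we obtain
$$S^{-1}=I-\Phi Z\tilde\Phi^TJ,\qquad S^TJS=J,\qquad S\Phi ZD^{-1}=\tilde\Phi Z.\tag{11}$$
Let
$$\tilde M=SMS^{-1},\qquad \tilde V=V+\tfrac14[\sigma,\Pi].$$
From (9) and (11), $\tilde\Phi_\xi=SM\Phi ZD^{-1}=\tilde M\tilde\Phi Z$. Since $(\Phi^TJ)_\xi=-Z\Phi^TJM$, it follows that $(\Pi_k)_\xi=\tilde M\Pi_{k-1}-\Pi_{k-1}M$. In particular,
$$\Pi_\xi=M-\tilde M,\qquad (\Pi_1)_\xi=\tilde M\Pi-\Pi M.\tag{12}$$
For $z\ne z_j$, the same differentiation and the identity $Z(I-z\Lambda)^{-1}=Z+z(I-z\Lambda)^{-1}$ give
$$T_\xi=z(\tilde MT-TM),\qquad T=I-z\tilde\Phi(I-z\Lambda)^{-1}\Phi^TJ.\tag{13}$$

For the time dependence, (9) gives $\Phi\Lambda D^{-1}=\tilde\Phi\Lambda+\Pi\tilde\Phi$. Hence
$$\tilde\Phi_t=\tfrac14\sigma\Phi\Lambda D^{-1}+V\tilde\Phi-\tfrac14\Pi\sigma\tilde\Phi=\tfrac14\sigma\tilde\Phi\Lambda+\tilde V\tilde\Phi,$$
$$S_t=\tfrac14[\sigma,\Pi]+\tilde V(S-I)-(S-I)V=\tilde VS-SV.$$
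The last identity yields $\tilde M_t=[\tilde V,\tilde M]$, and (12) yields $\tilde V_\xi=\frac14[\tilde M,\sigma]$.

Finally, multiply (9) and (10) by $D^{-1}$ on both sides and use (11). This gives the same equations for $\tilde M$, $\tilde\Phi$ and $\tilde D=-D^{-1}$. We have proved the following.

**Proposition 1.** *The pair $(\tilde M,\tilde V)$ solves (4), and $(\tilde\Phi,-D^{-1})$ are Darboux data for it.*

### Step 2: the new position and velocity

Write $\langle v,v'\rangle=v^TD^{-1}v'$, so that
$$\Pi=\begin{pmatrix}-\langle f,b\rangle&p\langle f,f\rangle\\-p^{-1}\langle b,b\rangle&\langle f,b\rangle\end{pmatrix}.$$
Assume that
$$\Delta:=1-\langle f,f\rangle=\frac{\det(D-ff^T)}{\det D}>0,$$
and define
$$\tilde X=X+\ln\Delta,\qquad \tilde U=\frac{2U-\langle f,\Lambda f\rangle+(1+\Delta)\langle f,b\rangle}{2\Delta},\qquad \tilde r=r,\tag{14}$$
$$\tilde H=B^THB,\qquad B=LS^{-1}\tilde L^{-1},\qquad \tilde h=\tilde H_{11}.\tag{15}$$
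Here $\tilde L$ is formed from $\tilde X$ and $\tilde U$. By (11), $\det B=1$ and $\tilde M=J\tilde L^T\tilde H\tilde L$. Thus $\tilde H\ge0$, $\det\tilde H=r^2$, and $\operatorname{tr}\tilde H$ is locally comparable to $\operatorname{tr}H$.

We must check that $\tilde H_{22}=\tilde X_\xi$ and $\tilde H_{12}=\tilde U_\xi$. Since $\tilde p=p-\Pi_{12}$, (12) gives $\tilde p_\xi=\tilde M_{12}$, which is the first claim.

For the second, put $\tilde W=\tilde M_{11}$. Formulas (14) and (12) give
$$2\tilde p\tilde U=2pU-(\Pi_1)_{12}-(p+\tilde p)\Pi_{11},$$
$$\partial_\xi(\Pi_1)_{12}=(W+\tilde W)(p-\tilde p)-(p+\tilde p)_\xi\Pi_{11},\qquad \partial_\xi\Pi_{11}=W-\tilde W.$$
As $(pU)_\xi=pW$, we get $(\tilde p\tilde U)_\xi=\tilde p\tilde W$, which is the second claim. So (14)–(15) define a state.

By (7) and (10),
$$\Delta_t=U(1-\Delta)-\tfrac12\langle f,\Lambda f\rangle+\tfrac12(1+\Delta)\langle f,b\rangle,$$
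that is, $\tilde X_t=\tilde U$. The matrix $\tilde V$ has the required form, with $\tilde V_{12}=-\tilde p/2$ and $\tilde p\tilde s=\Delta(ps+\frac12\langle b,b\rangle)$. We therefore set
$$\tilde Q=-\tilde U_t,\qquad \tilde P=\tilde p\tilde s-\tilde Q+\tfrac12\tilde U^2 .\tag{16}$$
By (2), (7) and (10), these functions are continuous and locally Lipschitz in $\xi$. Proposition 1 now gives (3) for the new variables.

A second transformation, with the data $(\tilde\Phi,-D^{-1})$, replaces $\Pi$, $(\Pi_1)_{12}$ and $S$ by $-\Pi$, $-(\Pi_1)_{12}$ and $S^{-1}$. It therefore restores $X$, $U$ and $H$. This proves our first result.

**Theorem 1.** *Let $(\Phi,D)$ be Darboux data for any conservative solution of (1), with $D$ invertible and $\Delta>0$. Then (14)–(16) define a conservative solution, with*
$$\tilde X=X+\ln\frac{\det(D-ff^T)}{\det D},\qquad \tilde U=\tilde X_t .$$
*The transformation preserves the CH reduction $r=0$. It is inverted by the data $(\Phi D^{-1},-D^{-1})$.*

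### Step 3: the eigenvalues and the energy

Fix a constant background $(u,\rho)=(a,\rho_0)\ne(0,0)$. By the symmetries $(u,\rho)\mapsto c(u,\rho)(x,ct)$ and $\rho\mapsto-\rho$, we may assume
$$a,\rho_0\ge0,\qquad a^2+\rho_0^2=1.$$
The CH equation has $a=1$. Put
$$\bar h=h-2\rho_0r+\rho_0^2X_\xi\ge0,\qquad e=(U-a)^2X_\xi+\bar h.$$
Then $X_\xi\bar h=U_\xi^2+(r-\rho_0X_\xi)^2$ and $h\le2\bar h+2X_\xi$. A state has *finite energy* if $X$ maps $\mathbb R$ onto $\mathbb R$ and
$$E=\int e\,d\xi=\|u-a\|_{H^1}^2+\|\rho-\rho_0\|_{L^2}^2+\nu_s(\mathbb R)<\infty .$$

A *finite-energy solution* is a conservative solution with $E$ finite and constant, and with $P,Q$ bounded at each time. Integrating
$$\big((P\pm Q)e^{\mp X}\big)_\xi=\mp e^{\mp X}(U^2X_\xi+\tfrac12h)$$
recovers the usual convolution formulas for $P$ and $Q$. So $U,P,Q$ are bounded in terms of $E$.

**The energy identity.** We have
$$e=K-2aW+X_\xi-2\rho_0r-\partial_\xi(U-a)^2.$$
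By (12),
$$\tilde K-K=\Pi_{12}M_{21}+\tilde p\,\partial_\xi\Pi_{21},\qquad \partial_\xi(\Pi_1)_{11}=-\Pi_{11}\partial_\xi\Pi_{11}+\tilde p_\xi\Pi_{21}-\Pi_{12}M_{21}.$$
Adding these shows that $\tilde K-K$ is the derivative of $\tilde p\,\Pi_{21}-\frac12\Pi_{11}^2-(\Pi_1)_{11}$. Therefore $\tilde e-e=\Omega_\xi$, where
$$\Omega=\langle f,\Lambda b\rangle-\Delta\langle b,b\rangle-\tfrac12\langle f,b\rangle^2-2a\langle f,b\rangle+\ln\Delta-(\tilde U-a)^2+(U-a)^2.\tag{17}$$

**Solutions of (6) at infinity.** We parametrize $\lambda=1/z\notin[2a-2,2a+2]$ by
$$\lambda=2a+w+w^{-1},\qquad 0<|w|<1,\qquad \kappa=\frac{1-w^2}{2(1+2aw+w^2)}>0.$$
At a fixed time, choose the label so that $X_\xi+\bar h=1$. Then $\bar h^2$, $U_\xi^2$ and $(r-\rho_0X_\xi)^2$ are at most $\bar h$. Also $\|U-a\|_\infty^2\le E$ and $\|U-a\|_2^2\le E+E^2$. The coefficient matrix of (6) is thus
$$\begin{pmatrix}za-\frac12&z\\-z&\frac12-za\end{pmatrix}+R(\xi),$$
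with $R\in L^2$, and $\|R\|_2\le C\sqrt E$ if $E\le1$. The constant part has eigenvalues $\pm\kappa$ and eigenvectors $(1,w^{\mp1})^T$.

Let $\mathcal I$ be a half-line, or the whole line, on which $\varepsilon=\|R\|_{L^2(\mathcal I)}$ is small. The function $v=b/f-w^{\mp1}$ obeys
$$(\partial_\xi\pm2\kappa)v=-zv^2+R_0+R_1v+R_2v^2,\qquad |R_i|\le C|R|.$$
Convolution with a one-sided exponential is a bounded right inverse of $\partial_\xi\pm2\kappa$ from $L^2(\mathcal I)$ to $H^1(\mathcal I)$. Contraction in a ball of radius $C\varepsilon$ gives solutions $(f_\pm,b_\pm)$ of (6) with $f_\pm>0$ and
$$\|b_\pm/f_\pm-w^{\mp1}\|_{H^1(\mathcal I)}+\|(\ln f_\pm)_\xi\mp\kappa\|_{L^2(\mathcal I)}\le C\varepsilon .\tag{18}$$
In particular,
$$f_\pm(\xi)/f_\pm(\xi')=\exp\big(\pm\kappa(\xi-\xi')+O(\varepsilon|\xi-\xi'|^{1/2})\big).\tag{19}$$
The constants are locally uniform in $w$.

At each end of the line, one solution decays exponentially, and $f$ grows exponentially for every solution not proportional to it. We say that $w$ is an *eigenvalue* if a nonzero solution decays at both ends. Equivalently, (8) has a nonzero solution in $H^1$. The coefficients of (7) are bounded, so decay at either end persists in time. Hence eigenvalues are conserved.

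**Insertion and deletion.** Let $w_1,\dots,w_N$ be distinct. With $q=Z(b+Uf)$, we have $f_\xi=U_\xi Zf+X_\xi(q-f/2)$. Together with (9), this gives
$$D_\xi=(Zf,\,q)\,H\,(Zf,\,q)^T\ge0,\qquad (D-ff^T)_\xi=(Zf,\,q-f)\,H\,(Zf,\,q-f)^T\ge0.\tag{20}$$
We use two kinds of Darboux data.

* *Insertion.* No $w_j$ is an eigenvalue, each $(f_j,b_j)\ne0$ decays at $-\infty$, and $D(-\infty)=\operatorname{diag}(c_j)$ with $c_j>0$. Put $\omega_j=w_j$.
* *Deletion.* Each $(f_j,b_j)$ is an eigenfunction, and $D(+\infty)=0$. Put $\omega_j=1/w_j$.

By (10), these conditions persist in time. In both cases,
$$\theta_j:=\frac{b_j}{f_j}\to\frac1{\omega_j},\qquad \frac{D_{ij}}{f_if_j}\to\Gamma_{ij}:=\frac1{1-\omega_i\omega_j}\qquad(\xi\to+\infty).\tag{21}$$
The first limit follows from (18), and for $i\ne j$ it implies the second.

For $i=j$, the ratio $\gamma=D_{jj}/f_j^2$ is bounded near $+\infty$, by (9) and (19). It satisfies
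$$\gamma_\xi+2(\ln|f_j|)_\xi\,\gamma=z_j^2(K+2W\theta_j+X_\xi\theta_j^2).\tag{22}$$
Hence $(\partial_\xi\pm2\kappa_j)(\gamma-\Gamma_{jj})\in L^2$ near $+\infty$, with the upper sign for insertion. So $\gamma\to\Gamma_{jj}$.

Expansion in a geometric series shows that $\Gamma$ is positive definite for insertion and negative definite for deletion. For insertion, (20) makes $D$ and $D-ff^T$ positive definite everywhere. For deletion, (20) and (21) make $D$ negative definite everywhere, so $\Delta\ge1$. In both cases Theorem 1 applies globally.

**The limiting values.** By a *bracket* we mean $\langle v,v'\rangle$, where $v$ and $v'$ are constant diagonal matrices applied to $f$ or $b$. At $-\infty$, $D$ tends to an invertible diagonal matrix, so all brackets and $\Omega$ tend to $0$.

At $+\infty$, the brackets tend to their values for $f_j=1$, $b_j=1/\omega_j$, $D=\Gamma$. To compute these values, let $y=\Gamma^{-1}(1,\dots,1)^T$. Comparing zeros, poles and the value at infinity gives
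$$1-\sum_j\frac{y_j}{1-\zeta\omega_j}=\prod_j\frac{\zeta-\omega_j}{\zeta-\omega_j^{-1}}.$$
In particular every $y_j\ne0$. Put $\mu=\sum(\omega_j^{-1}-\omega_j)$. Expansion at $\zeta=0$ and $\zeta=\infty$ gives
$$\Delta=\prod\omega_j^2,\quad \sum y_j\omega_j=\Delta\mu,\quad \sum\frac{y_j}{\omega_j}=\mu,\quad \sum\frac{y_j}{\omega_j^2}=\frac{\mu^2}2+\sum\frac{\omega_j^{-2}-\omega_j^2}2 .$$
Since $\Gamma_{ij}-1=\omega_i\Gamma_{ij}\omega_j$, we also have $\langle b,b\rangle=f^T(\Gamma-ff^T)^{-1}f=(1-\Delta)/\Delta$.

Substituting in (14) and (17), with $U=a$, we find
$$\tilde U=a,\qquad \Omega=\sum_j\mathcal E(\omega_j),\qquad \mathcal E(w):=\tfrac12(w^{-2}-w^2)+\ln w^2 .\tag{23}$$
Note that $\mathcal E(1/w)=-\mathcal E(w)$. For $0<|w|<1$ we have $\mathcal E(w)=\sinh\ell-\ell>0$, where $\ell=-\ln w^2$.

At each time, therefore, the brackets and $\ln\Delta$ are bounded. So $\tilde X$ is onto. The functions $\tilde P,\tilde Q$ are bounded too, being polynomials in $U,P,Q,\Delta^{-1}$ and brackets. Thus the new solution has finite energy, equal to $E+\sum\mathcal E(\omega_j)$.

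**The new eigenvalues.** The columns of $\tilde\Phi$ have $\tilde f=\Delta^{-1/2}D^{-1}f$, which decays at $-\infty$. At $+\infty$, $f_j\tilde f_j$ has a nonzero limit, because $y_j\ne0$.

After an insertion, the $\tilde f_j$ are therefore eigenfunctions and $-D^{-1}\to0$ at $+\infty$. The inverse data are then deletion data. After a deletion, the $\tilde f_j$ grow at $+\infty$ and $-D^{-1}(-\infty)$ is positive diagonal. The inverse data are then insertion data. Deletion data are unique up to rescaling $Y_j$ together with the $j$-th row and column of $D$, and this does not affect (14)–(15).

For any other $w$, the matrix $T$ in (13) has constant determinant. In the variables $(f,b)$ it is bounded and tends to $I$ at $-\infty$, so it maps eigenfunctions to eigenfunctions. The same holds for the inverse transformation. We have proved the following.

**Theorem 2.** *Let $w_1,\dots,w_N$ be distinct, with $0<|w_j|<1$. Once the $Y_j$ are normalized for each seed, insertion is a bijection between*

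* *pairs consisting of $c\in(0,\infty)^N$ and a finite-energy solution with none of the eigenvalues $w_j$, and*
* *finite-energy solutions with all of these eigenvalues.*

*Its inverse is deletion. The other eigenvalues are unchanged, and $\tilde E=E+\sum_j\mathcal E(w_j)$. The same holds for states.*

We call the result of an insertion into the constant solution an *$N$-soliton*. The constant is the only state with $E=0$, so deletion gives a sharp inequality of Lieb-Thirring type. Related trace formulas are in [27].

**Corollary.** *A finite-energy state with eigenvalues $w_1,\dots,w_N$ has $E\ge\sum_j\mathcal E(w_j)$. Equality holds exactly for the $N$-solitons.*

### Examples: $N$-soliton solution and one-soliton solution

**Example 1: $N$-soliton solution.** The constant seed has $X=\xi+at$, $f_j=e^{\kappa_j(\xi-\lambda_jt/2)}$ and $b_j=f_j/w_j$. Theorem 1 gives
$$x=\xi+at+\ln\frac{\tau_2}{\tau_0},\quad u=x_t,\quad \rho=\frac{\rho_0}{x_\xi},\qquad \tau_k=\det\Big(c_i\delta_{ij}+\frac{w_i^kf_if_j}{1-w_iw_j}\Big).\tag{24}$$
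If $\rho_0>0$, then $\det\tilde H>0$, so $x_\xi>0$ and the solution is smooth.

For the CH equation, $q_j=f_j/(1+w_j)$ and $D_\xi=qq^T$. Hence $\Delta+\Delta_\xi=(1-\langle f,q\rangle)^2$. Since $\det(D-qf^T)=\tau_1$, we obtain
$$x_\xi=\frac{\tau_1^2}{\tau_0\tau_2}.$$
If all $w_j>0$, expansion in principal minors gives $\tau_1\ge\tau_2$ and $\tau_1\ge\tau_0\prod w_j$, so $x_\xi\ge\prod w_j$. These are the smooth solitons of [4, 5, 6], with $w_j=(1-kp_j)/(1+kp_j)$ in the notation of [6]. Negative $w_j$ produce cuspons. In all cases the zeros of $x_\xi$ are isolated, so $\nu_s=0$.

**Example 2: one-soliton solution.** For $N=1$, put $\vartheta=\kappa(\xi-\xi_1-\lambda t/2)$. Then
$$\Delta=\frac{1+w^2e^{2\vartheta}}{1+e^{2\vartheta}},\qquad x=\xi+at+\ln\Delta,\qquad u=a+\frac{(1-\Delta)(\Delta-w^2)}{2w\Delta}.$$
This wave has speed $a+\lambda/2$ and energy $\mathcal E(w)$. For the CH equation with $w<0$, its cusp lies at $e^{2\vartheta}=1/|w|$.

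## 4 Application to the stability of multi-solitons

Fix $w=(w_1,\dots,w_N)$. Let $\mathcal M_w$ be the set of profiles $(u,\rho)=(\varphi,\varrho)$ given by (24), with $c\in(0,\infty)^N$. We call $w$ *regular* if $\rho_0>0$ or all $w_j>0$.

The energy distance from a state to such a profile is
$$d=\big(\|u-\varphi\|_{H^1}^2+\|\rho-\varrho\|_{L^2}^2+\nu_s(\mathbb R)\big)^{1/2}.$$
Constants in this section depend only on $w$ and the background. In particular, they are independent of $c$.

### Step 1: the excess energy is quadratic

On $H^1\oplus L^2(\mathbb R)\oplus L^2(\nu_s)$, with squared norm $\int(\psi_x^2+\psi^2/4)$ on the first factor, consider the quadratic form
$$\int(u\psi^2+2u_x\psi\psi_x+2\rho\psi\psi_1)\,dx+2\int\psi\psi_2\,d\nu_s .$$
It defines a bounded self-adjoint operator $\mathcal A$. Eliminating $\psi_1,\psi_2$ turns the eigenvalue equation for $\lambda\ne0$ into (8).

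Let $\mathcal A_0$ be the operator of $(\varphi,\varrho)$, extended by zero on $L^2(\nu_s)$. Since $H^1\subset L^\infty$, we have $\|\mathcal A-\mathcal A_0\|\le Cd$.

For the constant state, the Fourier transform gives the spectrum $[2a-2,2a+2]$, which contains $0$. The operator $\mathcal A_0$ is a compact perturbation of that case, as one sees by approximating $\varphi-a$ and $\varrho-\rho_0$ with test functions. By Weyl's theorem and Theorem 2, its spectrum outside this interval consists exactly of the simple eigenvalues $\lambda(w_j)$. Their isolation distances are therefore independent of $c$.

For small $d$, perturbation theory for a simple eigenvalue [28] gives eigenvalues $w_j'$ of the state with
$$\lambda(w_j')=\lambda(w_j)+\big((\mathcal A-\mathcal A_0)\Psi_j,\Psi_j\big)+O(d^2),$$
where $\Psi_j$ is the unit eigenvector of $\mathcal A_0$. The third component of $\Psi_j$ is zero. So the middle term is linear in $(u-\varphi,\rho-\varrho)$ and independent of $\nu_s$.

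Expanding the energy as well, we obtain
$$E-\sum\mathcal E(w_j')=\mathcal L(u-\varphi,\rho-\varrho)+O(d^2),$$
with a linear functional $\mathcal L$ depending only on the profile.

Every $H^1\times L^2$ perturbation of the profile is represented by a state with $\nu_s=0$, using the label $\xi=x+\int_{-\infty}^x(u_x^2+(\rho-\rho_0)^2)$. By the Corollary, the left side is nonnegative for all small perturbations. Hence $\mathcal L=0$, and
$$|w'-w|\le\varepsilon,\qquad E-\sum\mathcal E(w_j')\le\varepsilon^2,\tag{25}$$
with $\varepsilon=Cd$. Both conditions in (25) are conserved by the flow.

### Step 2: comparison in the variable $\xi$

Take any state satisfying (25) with $\varepsilon$ small, and mark its Lagrangian variables with tildes. By Theorem 2, it is obtained by inserting $w'$ into a seed of energy at most $\varepsilon^2$. Label the seed so that $X_\xi+\bar h=1$ and $|X-\xi|\le\varepsilon^2$. Then (18) and (19) hold on the whole line. Put
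$$n_j=\frac{f_j^2}{c_j+f_j^2},\qquad \gamma_{ij}=\frac{D_{ij}-c_j\delta_{ij}}{f_if_j},\qquad \pi=(w',U,\theta,\gamma).$$

For the constant seed, $\pi$ equals $\pi_0(w')=(w',a,(1/w_j'),\Gamma(w'))$. For our seed, (19) bounds $\gamma_{jj}$ uniformly, and $\gamma_{jj}$ solves (22). Together with (18) and the formula for $D_{ij}$, this gives
$$\|\pi-\pi_0(w')\|_{L^2\cap L^\infty}\le C\varepsilon.\tag{26}$$

Choose $\xi_j$ with $n_j(\xi_j)=\frac12$. With $\kappa_j=\kappa(w_j)$, set
$$n_j^0=\big(1+e^{-2\kappa_j(\xi-\xi_j)}\big)^{-1},\qquad \Theta(\xi)=\sum_je^{-\kappa_j|\xi-\xi_j|}.$$
By (19), $|\ln(f_j^2/c_j)-2\kappa_j(\xi-\xi_j)|\le C\varepsilon(1+|\xi-\xi_j|)$. Therefore
$$|n-n^0|\le C\varepsilon\Theta.\tag{27}$$
Let $(\varphi,\varrho)\in\mathcal M_w$ be the soliton with $n=n^0$ and $\pi=\pi_0(w)$. We mark its variables with a superscript $0$.

The transformation depends on $(n,\pi)$ in a uniformly smooth way. With $F=\operatorname{diag}(f_j)$, and $n$ viewed as a diagonal matrix,
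$$FD^{-1}F=(I-n+n\gamma)^{-1}n,\qquad \Delta=\frac{\det(I-n+n(\gamma-\mathbf 1\mathbf 1^T))}{\det(I-n+n\gamma)} .$$
For $n\in[0,1]^N$, these determinants are convex combinations of the principal minors of $\gamma-\mathbf 1\mathbf 1^T$ and of $\gamma$. Both matrices are positive definite for $\pi$ near $\pi_0(w)$. The factors $p$ cancel in $B$. Thus $\ln\Delta$, $\tilde U$ and $B$ are real analytic in $(n,\pi)$ near the compact set $[0,1]^N\times\{\pi_0(w)\}$.

Introduce the Hermitian matrix $\hat H=H-irJ\ge0$. Since $\det B=1$, it transforms into $B^T\hat HB$. Put
$$\beta=(\beta_1,\beta_2)=(i\rho_0,1)B,\qquad g=\beta_1-i\rho_0\beta_2.$$
For the constant seed, $B^T\hat HB=\beta^*\beta$. With $G^0=\varphi_x+i(\varrho-\rho_0)$, this says
$$X^0_\xi=|\beta_2^0|^2,\qquad U^0_\xi+i\rho_0=\overline{\beta_2^0}\,\beta_1^0,\qquad G^0\circ X^0=g^0/\beta_2^0.\tag{28}$$

We claim that $\tilde U-a$ and $g$ vanish when $n$ is a vertex of the cube and $\pi=\pi_0(w)$. For $\tilde U$, this is (23) applied to the indices with $n_j=1$.

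For $g$, note that on a soliton $\partial_\xi$ acts as the vector field
$$\mathcal D=\sum2\kappa_jn_j(1-n_j)\partial_{n_j},$$
which vanishes at the vertices. Hence $X_\xi^0=1+\mathcal D\ln\Delta$ and $U^0_\xi=\mathcal D\tilde U$ extend to the vertices with values $1$ and $0$. By (28), $g=0$ there.

The same holds with any nearby $w'$ in place of $w$. So the $w'$-derivatives of $\tilde U$ and $g$ at $(n^0,\pi_0(w'))$ are $O(\Theta)$. Combining this with (26) and (27), we get
$$\|\tilde X-X^0\|_\infty+\|\beta-\beta^0\|_\infty+\|\tilde U-U^0\|_2+\|g-g^0\|_2\le C\varepsilon,\tag{29}$$
$$|g^0|+|\beta^0_\xi|+|X^0_\xi-1|\le C\Theta,\qquad |X^0-\xi|\le C.\tag{30}$$

### Step 3: comparison in the variable $x$

We first estimate the set $\Sigma_\eta=\{\xi:X^0_\xi<\eta\}$. If $w$ is regular, it is empty for a fixed $\eta>0$. For $\rho_0=0$ this was shown in Example 1, and for $\rho_0>0$ it follows from (28) and $|\beta^0_1|\le C$.

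In general, regard $X^0_\xi$ as an analytic function on the cube. Every trajectory of $\mathcal D$ tends to a vertex, where this function equals $1$. So its $\mathcal D$-derivatives cannot all vanish at one point. By compactness there are $l\ge1$ and $c_*>0$ with
$$\max_{0\le k\le l}|\partial_\xi^kX^0_\xi|\ge c_*\quad\text{everywhere}.$$
All these derivatives, and the next one, are uniformly bounded.

By (30), $\Sigma_{1/2}$ is covered by a bounded number of short intervals, on each of which one of these derivatives has modulus at least $c_*/2$. We use the sublevel set lemma [29]: if $|\phi^{(k)}|\ge1$ on an interval and $k\ge1$, then $|\{|\phi|<\eta\}|\le C_k\eta^{1/k}$. For small $\eta$ it gives
$$|\Sigma_\eta|\le C\eta^{1/l}.\tag{31}$$

Let $\chi$ be smooth with values in $[0,1]$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Define $G$ by
$$G\circ X^0=\chi(X^0_\xi/\eta)\,g^0/\beta_2^0.$$
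By (28) and (30),
$$|G|+|G_x|\le C\eta^{-3}\Theta,\qquad \|G-G^0\|_2^2=\int(1-\chi)^2|g^0|^2d\xi\le C|\Sigma_\eta|.\tag{32}$$

With $v=(1,\,-i\rho_0-G\circ\tilde X)^T$, a change of variables gives
$$\|u_x+i(\rho-\rho_0)-G\|_2^2+\nu_s(\mathbb R)=\int(Bv)^*\hat H(Bv)\,d\xi,$$
where $\hat H$ belongs to the seed. Now $Bv=(Bv)_1(1,-i\rho_0)^T+(0,\beta v)^T$. The integrand is therefore at most
$$2|(Bv)_1|^2\,\bar h+2X_\xi|\beta v|^2.$$
Here $\int\bar h\le\varepsilon^2$, $X_\xi\le1$, and
$$\beta v=(g-g^0)-(\beta_2-\beta_2^0)\,G\circ\tilde X-\beta_2^0\,(G\circ\tilde X-G\circ X^0)+(1-\chi)g^0.$$
From (29) and (32) we conclude that
$$\|u_x-\varphi_x\|_2^2+\|\rho-\varrho\|_2^2+\nu_s(\mathbb R)\le C\big(\varepsilon^2\eta^{-6}+|\Sigma_\eta|\big).\tag{33}$$

It remains to bound $u-\varphi$ in $L^2$. Since $\tilde X_\xi$ is bounded, (29) gives
$$\|u-\varphi\|_2^2\le C\varepsilon^2+C\int|\varphi\circ\tilde X-\varphi\circ X^0|^2d\xi .$$
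For regular $w$, we have $|\varphi_x|\le C\Theta$, so the integral is $O(\varepsilon^2)$. In general the integrand is at most $C\varepsilon\int_{|x-\xi|\le C}\varphi_x^2\,dx$, so the integral is $O(\varepsilon)$.

In (33), take $\eta$ fixed if $w$ is regular. Otherwise take $\eta=\varepsilon^{1/6}$ and use (31). This proves a quantitative form of the Corollary.

**Proposition 2.** *A state satisfying (25) with $\varepsilon$ small lies within distance $C\varepsilon^\alpha$ of $\mathcal M_w$. Here $\alpha=1$ for regular $w$, and $\alpha=1/(12l)$ otherwise.*

For a finite-energy solution, let $\delta(t)$ be its distance from $\mathcal M_w$ at time $t$. If $\delta(0)$ is small, Step 1 gives (25) at all times, and Proposition 2 applies.

If $\delta(0)$ exceeds a fixed threshold, conservation of energy and the triangle inequality give
$$\delta(t)\le\delta(0)+2\Big(\sum\mathcal E(w_j)\Big)^{1/2}\le C\delta(0).$$
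The roles of the times $0$ and $t$ may be exchanged. We arrive at our last result.

**Theorem 3.** *Let $w_1,\dots,w_N$ be distinct, with $0<|w_j|<1$. There are $C$ and $\alpha\in(0,1]$, depending only on $w$ and the background, such that every finite-energy solution of (1) satisfies*
$$\delta(t)\le C\big(\delta(0)^\alpha+\delta(0)\big)$$
*at all times, including times of wave breaking. For the smooth $N$-solitons of the CH equation (all $w_j>0$), and for all $N$-solitons of the 2CH system with $\rho_0>0$,*
$$C^{-1}\delta(0)\le\delta(t)\le C\delta(0).$$

## 5 Conclusions and discussions

In Lagrangian variables the DT acts on the matrix $H$ by a congruence. It therefore preserves $H\ge0$, the condition that keeps $u$ single-valued, whatever the sign or regularity of the momentum. This extends the CH construction of [6] to all finite-energy conservative seeds, to cuspons, and to the 2CH system. Together with the energy identity, it gives stability of every multi-soliton in the energy space. The lower bound in Theorem 3 shows that the linear rate for smooth multi-solitons cannot be improved.

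Some questions remain open. We have not optimized the exponent $\alpha$ for cuspons, and our constants are not uniform as eigenvalues merge or $N$ grows. Theorem 1 holds on the zero background, but Theorems 2 and 3 do not cover it, so peakons need a separate argument. The modified CH equation, which is also considered in [6], is not treated here.
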